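\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Integral multiples on elliptic curves near the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\h}{\hat{h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
Ingram proved that a point on a minimal elliptic curve over $\QQ$ has at most one integral multiple beyond a threshold governed by the Tamagawa numbers. We eliminate this exceptional multiple for all curves $y^2=x^3+Ax+B$ with $|4A^3+27B^2|\leq\max\{|A|^3,B^2\}^{1-\delta}$: if $P$ has infinite order and $nP$ is integral, then $n$ is bounded in terms of $\delta$ alone. This follows from a uniform version of Siegel's theorem, valid in any rank. We also show that, in any non-constant polynomial family of elliptic curves, a section which takes an integral value at a large integer has polynomial coordinates, and that a uniform primitive divisor theorem holds on the large integer fibres. The main tool is an irrationality measure for values of algebraic functions of several variables.
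\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a point of infinite order on a minimal elliptic curve $E/\QQ$. One expects an absolute bound on the integers $n$ for which $nP$ is integral. The \emph{number} of such $n$ is known to be bounded for large classes of curves, by work of Silverman \cite{silvsieg} and of Hindry and Silverman \cite{hs}; see \cite{amoyal} for a recent approach. Their \emph{size} is harder to control. Ingram \cite{ingram} proved that $nP$ is integral for at most one $n>CM^{16}$, where $M$ is the least positive integer such that $MP$ has non-singular reduction everywhere. Stange \cite{stange} replaced this threshold by one depending on the ratio of the height of $E$ to that of $P$. In both theorems one multiple escapes. The reason is that the known lower bounds for linear forms in elliptic logarithms \cite{david} are not linear in the height $h(E)$ of the curve, so that they bound the exceptional multiplier only by a power of $h(E)$.

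We remove the exception for curves which are close to the cusp at the real place. Throughout, $E$ is given by an equation $y^2=x^3+Ax+B$ with $A,B\in\ZZ$, and $j$ is its $j$-invariant. We take
$$h(E)=\max\{h(j),\ \log\max\{4|A|,4|B|\}\}$$
as in \cite{ingram}, and we set
$$\rho(E)=\frac{h(E)}{\log(2+|j|)}.$$
For a point $Q\neq\Ocal$ in $E(\QQ)$, let $D_Q^2$ be the denominator of $x_Q$, with $D_Q>0$. A \emph{primitive divisor} of $D_{nP}$ is a prime dividing it but dividing no $D_{mP}$ with $1\leq m<n$.

\begin{theorem}\label{th:main}
For every $K\geq1$ there is a constant $C$ such that the following holds. If $\rho(E)\leq K$ and $P\in E(\QQ)$ has infinite order, then $nP$ is not integral for any $n>C$. If moreover $\log D_P\leq Kh(E)$, for instance if $P$ is integral, then $D_{nP}$ has a primitive divisor for every $n>C$.
\end{theorem}

Up to finitely many curves, a bound on $\rho(E)$ amounts to an inequality
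$$|4A^3+27B^2|\leq\max\{|A|^3,B^2\}^{1-\delta}$$
with a fixed $\delta>0$. No condition is placed on the primes of bad reduction or on the Tamagawa numbers. For $\delta<1/2$ the inequality is satisfied by $\gg H^{5/6-\delta}$ of the $\asymp H^{5/6}$ pairs $(A,B)$ with $\max\{|A|^3,B^2\}\leq H$. A single value of $K$ covers a curve with each integer invariant $j\neq0,1728$, namely $y^2=x^3-3j(j-1728)x-2j(j-1728)^2$. Still, for each $K$ these curves have density zero, and we do not obtain an absolute bound for all curves.

Primitive divisors exist for all large $n$ by a theorem of Silverman \cite{silvwief}. As far as we know, the earlier unconditional bounds which allow no exception either depend on the curve \cite{verzobio}, or concern particular families, mostly twists of a single curve \cite{emw,is}.

Theorem~\ref{th:main} comes from a uniform version of Siegel's theorem. This applies equally to linear combinations of several points, a case which Stange \cite{stange} singles out as beyond the earlier methods.

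\begin{theorem}\label{th:siegel}
For every $r\geq1$, $K\geq1$ and $\epsilon>0$ there is a constant $C$ such that the following holds. Suppose that $\rho(E)\leq K$, and that $P_1,\dots,P_r\in E(\QQ)$ satisfy $\h(P_i)\leq Kh(E)$. If $Q\in E(\QQ)\setminus\{\Ocal\}$ has a positive multiple in the group generated by the $P_i$, then
$$\log^+|x_Q|\leq\epsilon\,\h(Q)+Ch(E).$$
\end{theorem}

In particular, the integral points among these $Q$ satisfy $\log^+|x_Q|\ll h(E)$, which is the bound predicted by the Hall--Lang conjecture.

In one-parameter families no hypothesis on the size of $j$ is needed.

\begin{theorem}\label{th:pencil}
Let $\Ecal:y^2=x^3+A(t)x+B(t)$, with $A,B\in\ZZ[t]$, be an elliptic curve which is not isomorphic over $\CC(t)$ to a curve with constant coefficients. There is a constant $C$ such that, for every integer $t$ with $|t|>C$ and every $P\in\Ecal(\QQ(t))$:
\begin{enumerate}
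\item[(a)] if the specialization $P_t$ is integral, then the coordinates of $P$ are polynomials;
\item[(b)] if $P$ has infinite order, then $D_{nP_t}$ has a primitive divisor for every $n>C$.
\end{enumerate}
\end{theorem}

Statements like (a) have been proved for individual families by arguments specific to each; see for example \cite{dujella,duquesne}. Part (a) is an elliptic counterpart of the problem of Thomas \cite{thomas} on families of Thue equations, which has been studied in general by Amoroso, Masser and Zannier \cite{amz}.

Our starting point is Siegel's own reduction. If $|x_Q|$ is large and $Q=\ell P'+R$, then $x_{P'}$ is a very good rational approximation to an algebraic number of degree at most $\ell^2$. As $E$ varies, so does the field containing this number, and Roth's theorem with moving targets \cite{vojta} does not apply. On a Tate curve, however, dividing a point by $\ell$ only requires extracting one $\ell$th root. We show that this smaller local degree governs the exponent of approximation.

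To state the result, let $X$ be a smooth, projective, geometrically irreducible variety of positive dimension over $\QQ$, with function field $F$ and an ample height $h_X\geq1$. Let $\Sigma$ be a divisor on $X$ with simple normal crossings, and let $S$ be a component of $\Sigma$, irreducible over $\QQ$. Write $F_S$ for the completion of $F$ along $S$. Let $\lambda_S=-\log\|1_S\|$ be an archimedean local height for $S$, given by a continuous metric on $\Ocal(S)$. For $G\in F[T]$, let $G_x$ denote the specialization of $G$ at $x$.

\begin{theorem}\label{th:measure}
For every $\delta>0$ there is a constant $c=c(X,h_X,S,\delta)$ with the following property. Let $G\in F[T]$ be monic. Suppose that its splitting field is unramified over $X\setminus\Sigma$, and that its irreducible factors over $F_S$ have degree at most $e$. Then there are a dense open set $U\subseteq X$ and a constant $C$ such that
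$$-\log|\alpha-\beta|\leq c\,e\,h(\beta)+Ch_X(x)$$
whenever $x\in U(\QQ)$ satisfies $\lambda_S(x)\geq\delta h_X(x)$, $\alpha\in\CC$ is a root of $G_x$, and $\beta\neq\alpha$ is rational.
\end{theorem}

What matters is that $c$ does not depend on $G$. For functions of one variable, measures of this general kind go back to work on the Thue--Siegel method by Bombieri and Mueller \cite{bm} and by Chudnovsky \cite{chud}. Making the auxiliary polynomial compatible with a Galois group is an idea of Bombieri \cite{bombieri}, and the use of splitting along the boundary is that of Runge's method (compare \cite{bp}). In our situation $x$ is close only to a divisor, and is otherwise unconstrained.

We normalize $\h$ as in \cite{aec}, so that it is close to $\frac12h(x_Q)$, and we put $\log^+u=\max\{\log u,0\}$. Algebraic numbers are regarded as complex numbers. All results are unconditional, but we do not compute the constants.

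Section~\ref{sec:heights} collects the facts about heights that we need. Section~\ref{sec:zero} contains a non-vanishing lemma for Taylor series of algebraic functions, which is used in Section~\ref{sec:measure} to prove Theorem~\ref{th:measure}. Theorems~\ref{th:siegel} and~\ref{th:main} are deduced in Section~\ref{sec:cusp}, and Section~\ref{sec:pencil} treats one-parameter families.

\section{Heights and elliptic divisibility sequences}\label{sec:heights}

The material in this section is essentially known. By \cite{silvdiff}, every $Q\neq\Ocal$ in $E(\QQ)$ satisfies
\begin{equation}\label{eq:hdiff}
\h(Q)=\tfrac12h(x_Q)+O(h(E))=\log D_Q+\tfrac12\log^+|x_Q|+O(h(E)).
\end{equation}
Parametrize $E(\CC)$ by $z\mapsto(\wp(z),\frac12\wp'(z))$. Let $\|Q\|$ be the least absolute value of an elliptic logarithm of $Q$, and let $\omega$ be a shortest non-zero period. Then
\begin{equation}\label{eq:dist}
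\log|\omega|=O(h(E)),\qquad \tfrac12\log^+|x_Q|=-\log\|Q\|+O(h(E)).
\end{equation}
Indeed, the period lattice is $\omega(\ZZ+\tau\ZZ)$, with $\tau$ in the usual fundamental domain and $2\pi\Im\tau=\log^+|j|+O(1)$. The first estimate follows from the product formula for the discriminant. The second holds because $\wp(z)=z^{-2}+O(|\omega|^{-2})$, uniformly in $\tau$, when $0$ is a lattice point nearest to $z$.

The next lemma is proved by the method of Hindry and Silverman \cite{hs}.

\begin{lemma}\label{lem:lang}
If $\rho(E)\leq K$ and $P\in E(\QQ)$ has infinite order, then $\h(P)\gg_Kh(E)$.
\end{lemma}

\begin{proof}
We use the formulae for N\'eron's local heights $\lambda_w$ in \cite[VI.3, VI.4]{ataec}. Let $\mathbf B_2$ be the periodic function equal to $t^2-t+\frac16$ on $[0,1]$, and let $N=\lceil5K\rceil+1$. The map $z\mapsto\Im(z/\omega)/\Im\tau$ defines a homomorphism $E(\CC)\to\RR/\ZZ$. Among $\Ocal,P,\dots,10NP$ there are $N$ points $Q_1,\dots,Q_N$ whose images lie in an interval of length $1/10$. Since $\frac12\mathbf B_2(1/10)>1/30$, we have
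$$\lambda_\infty(Q_a-Q_b)\geq\tfrac1{30}\log^+|j|-O(1)\qquad(a\neq b).$$

Pass to a field over which $E$ has split semistable reduction. At a finite place $w$ there is a homomorphism $t_w$ to $\RR/\ZZ$ with $\lambda_w(Q)\geq\frac12\mathbf B_2(t_w(Q))\log^+|j|_w$. The Fourier coefficients of $\mathbf B_2$ are non-negative, so the mean of $\mathbf B_2(t_w(Q_a-Q_b))$ over $a\neq b$ is at least $-1/(6(N-1))$. Summing over all places gives
$$100N^2\h(P)\geq\frac{\log^+|j|}{30}-\frac{h(j)}{12(N-1)}-O(1)\geq\frac{h(E)}{60K}-O(1).$$
This proves the lemma for all but finitely many $E$. On each remaining curve, $\h$ has a positive minimum on the non-torsion rational points.
\end{proof}

\begin{lemma}\label{lem:prim}
Let $P\in E(\QQ)$ have infinite order and let $n\geq2$. If $D_{nP}$ has no primitive divisor, then
$$n^2\h(P)\leq\log^+|x_{nP}|+O(h(E)\log n).$$
\end{lemma}

\begin{proof}
Let $q$ be a prime dividing $D_{nP}$. The $m$ with $q\mid D_{mP}$ are the multiples of a single integer, so $q\mid D_{(n/p)P}$ for some prime $p\mid n$. In the formal group of a short Weierstrass equation one has $[p]z=pz+O(z^5)$, with integer coefficients. Hence $\ord_qD_{nP}=\ord_q(pD_{(n/p)P})$. It follows that $D_{nP}$ divides $\prod_{p\mid n}pD_{(n/p)P}$. By \eqref{eq:hdiff} and the inequality $\sum_pp^{-2}<\frac12$,
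$$\log D_{nP}\leq\tfrac12n^2\h(P)+O(h(E)\log n).$$
Now apply \eqref{eq:hdiff} to $nP$.
\end{proof}

Finally we record a weak form of David's lower bound \cite[Th\'eor\`eme~2.1]{david}, applied to two periods and to logarithms of $P_1,\dots,P_r$. Only its polynomial shape will be used.

\begin{lemma}[David]\label{lem:david}
For each $r$ there is a constant $c$ such that, if $P_1,\dots,P_r\in E(\QQ)$ and $Q=\sum n_iP_i\neq\Ocal$ with $|n_i|\leq N$, then
$$-\log\|Q\|\leq\Big(2+h(E)+\sum_i\h(P_i)+\log N\Big)^{c}.$$
\end{lemma}

\section{Taylor expansions of algebraic functions}\label{sec:zero}

Let $\xi=(\xi_1,\dots,\xi_m)$ be independent variables, let $F'$ be an extension of $\QQ(\xi)$ of finite degree $n_0$, and let $\theta$ be a primitive element which is integral over $\ZZ[\xi]$. Each $u\in\QQ[\xi,\theta]$ is uniquely a sum $\sum u_{i,\nu}\theta^i\xi^\nu$ with $0\leq i<n_0$. The \emph{degree} of $u$ is the largest $|\nu|$ which occurs. For $u\in\ZZ[\xi,\theta]$ we put
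$$\size(u)=\max\Big\{\deg u,\ \log^+\sum|u_{i,\nu}|\Big\},$$
so that $\size(uv)\leq\size(u)+\size(v)+O(1)$.

Let $X'$ be a variety over $\QQ$ with function field $F'$; it need not be geometrically irreducible. We consider algebraic points $y$ of $X'$ with $\xi(y)\in\QQ^m$, and write
$$k=\QQ(y),\qquad h=\max\{1,h(1:\xi_1(y):\dots:\xi_m(y))\}.$$
A statement holds for \emph{general} $y$ if it holds for all such $y$ outside a proper closed subset of $X'$. For example, if $g\in F'$ is fixed, then $h(g(y))=O(h)$ for general $y$. At a general $y$ the map $\xi$ is \'etale, so a function $g$ regular at $y$ has a Taylor expansion $\iota(g)\in k[[z]]$ in the variables $z=\xi-\xi(y)$. The map $\iota$ is injective.

For a place $w$ of $k$, the absolute value $|\cdot|_w$ extends the usual one on $\QQ$, and $n_w=[k_w:\QQ_w]/[k:\QQ]$. Put $\epsilon_w=2$ if $w$ is archimedean, and $\epsilon_w=1$ otherwise. The first lemma is a form of Eisenstein's theorem.

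\begin{lemma}\label{lem:eis}
Fix finitely many non-zero elements of $F'$. For general $y$ there are numbers $R_w\geq1$, almost all equal to $1$, with $\sum n_w\log R_w=O(h)$ and with the following property. If $g$ is a product of $n$ of the given elements, repetitions allowed, then the coefficient of $z^\nu$ in $\iota(g)$ has $w$-adic absolute value at most $\epsilon_w^{mn+|\nu|}R_w^{|\nu|}|g(y)|_w$.
\end{lemma}

\begin{proof}
First let $g$ be one of the given elements, and write $\iota(g)=g(y)(1+f)$ with $f=\sum_{\nu\neq0}f_\nu z^\nu$. For general $y$, the minimal equation of $g$ over $\QQ(\xi)$ can be rewritten as
$$f=\sum_{\nu,i}a_{\nu,i}z^\nu f^i.$$
Here the sum runs over a fixed finite set of pairs with $\nu\neq0$ or $i\geq2$, and $h(a_{\nu,i})=O(h)$. By induction, $f_\nu$ is a polynomial of degree at most $2|\nu|-1$ in the $a$'s, with non-negative integer coefficients. Its value when all the $a$'s equal $1$ is at most $C^{|\nu|}$, by the holomorphic implicit function theorem. So $|f_\nu|_w\leq R_w^{|\nu|}$, where $R_w=\max\{1,|a_{\nu,i}|_w\}^2$, multiplied by $C$ if $w$ is archimedean.

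Take the largest of these $R_w$ over the given elements. The coefficient of $z^\nu$ in a product of $n$ series is a sum of at most $2^{mn+|\nu|}$ products of coefficients, and the lemma follows.
\end{proof}

The next lemma is essentially the case of one factor in Faltings's product theorem \cite{faltings}. We give a direct proof.

\begin{lemma}\label{lem:mult}
For every $m\geq1$ and $c\geq1$ there is a non-zero $\Omega\in\ZZ[\xi_1,\dots,\xi_m]$ with the following property. If $\mu\geq1$, and a non-zero $W\in\ZZ[\xi]$ with $\size(W)\leq c\mu$ vanishes to order at least $\mu$ at $a\in\QQ^m$, then $\Omega(a)=0$.
\end{lemma}

\begin{proof}
We use induction on $m$. The Mahler measure is multiplicative, and its logarithm differs from that of the sum of the absolute values of the coefficients by $O(\deg)$. So, after increasing $c$, we may discard the irreducible factors of $W$ which do not vanish at $a$. If some irreducible factor occurs with exponent at least $\mu/2$, then it has bounded degree and bounded Mahler measure. There are finitely many such polynomials, and we include them all as factors of $\Omega$. When $m=1$ this case always occurs.

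Otherwise, each irreducible factor of $W$ fails to divide some $\partial^\nu W/\nu!$ with $|\nu|<\mu/2$. There are at most $c\mu$ factors, so some linear combination $W'$ of these derivatives, with integer coefficients in $[0,c\mu]$, is coprime to $W$. Both $W$ and $W'$ vanish at $a$ to order at least $n=\lceil\mu/2\rceil$. Multiply $W$ by $\xi_m^{2n}-b$, with an integer $b=O(\mu)$ chosen so that $W$ and $W'$ remain coprime. Their resultant with respect to $\xi_m$ is a non-zero polynomial in $\xi_1,\dots,\xi_{m-1}$ of size $O(\mu^2)$.

To estimate its order of vanishing, translate $a$ to the origin. The Sylvester matrix has at least $2n$ columns. Its entry in the row of $\xi_m^sW$ or $\xi_m^sW'$ and the column of $\xi_m^t$ has order at least
$$(n+s-t)^+\geq(2n-t)^+-(n-s)^+.$$
So the resultant vanishes at $(a_1,\dots,a_{m-1})$ to order at least $n(2n+1)-n(n+1)=n^2$. The inductive hypothesis applies, with $n^2$ in place of $\mu$.
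\end{proof}

In the following non-vanishing lemma it is essential that the exceptional set is independent of $d$.

\begin{lemma}\label{lem:nonzero}
Fix $N\geq1$, $c\geq1$ and $\eta>0$. There is a constant $C$ such that the following holds for general $y$, simultaneously for all $d\geq1/\eta$. Let $u_1,\dots,u_N\in\ZZ[\xi,\theta]$ have size at most $cd$. Let $p_1,\dots,p_N\in k[T]$ have degree at most $c$ and coefficients of height at most $ch$. Suppose that
$$\Phi_0(T)=\sum_n\iota(u_n)p_n(T)\in k[[z]][T]$$
is non-zero. Then for every $\beta\in\QQ$ with $h(\beta)>C(d+h)$, the series $\Phi_0(\beta)$ is non-zero and has order less than $\eta d+N$.
\end{lemma}

\begin{proof}
Let $F_0$ be the algebraic closure of $\QQ$ in $F'$, which is the field of constants for the derivations $\partial/\partial\xi_i$. Choose among the $u_n$ a basis $v_1,\dots,v_s$ of their span over $F_0$. By the usual criterion for linear independence over the constants, some generalized Wronskian
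$$W=\det(\partial^{\nu_i}v_l)_{1\leq i,l\leq s},\qquad|\nu_i|<s,$$
is non-zero. After multiplication by a fixed non-zero element of $\ZZ[\xi]$, it lies in $\ZZ[\xi,\theta]$ and has size $O(d)$. The norm of this product to $\QQ(\xi)$ is a non-zero element of $\ZZ[\xi]$ of size $O(d)$, and vanishes at $\xi(y)$ to at least the order of $\iota(W)$. By Lemma~\ref{lem:mult}, with $\mu=\eta d$, the order of $\iota(W)$ is less than $\eta d$ for $y$ outside a closed set depending only on the fixed data. A column operation now shows that every non-trivial $k$-linear combination of the $\iota(v_l)$ has order less than $\eta d+N$.

Write $u_n=\sum_lc_{n,l}v_l$ with $c_{n,l}\in F_0$. In terms of a fixed basis of $F_0$ over $\QQ$, these relations form a linear system with a unique solution, boundedly many unknowns, and integer coefficients of absolute value $\exp(O(d))$. By Cramer's rule, $h(c_{n,l})=O(d)$. Therefore $\Phi_0=\sum_l\iota(v_l)q_l(T)$, where the $q_l\in k[T]$ are not all zero and have coefficients of height $O(d+h)$. The roots of a non-zero $q_l$ also have height $O(d+h)$. So if $C$ is large, $\Phi_0(\beta)$ is a non-trivial combination of the $\iota(v_l)$.
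\end{proof}

\section{An irrationality measure with moving targets}\label{sec:measure}

In this section we prove Theorem~\ref{th:measure}. We construct a polynomial $\Phi(T)$ whose coefficients are functions on the Galois cover defined by $G$. Along each component of the cover above $S$, it is made to vanish to high order for only $e$ values of $T$, so that its degree in $T$ can be $O(e)$. Nevertheless, its value at $\beta$ turns out to be small at \emph{every} archimedean place.

Let $m=\dim X$. Choose a very ample divisor $L$ such that $L+S$ is also very ample, and sections $s_0,\dots,s_m$ of $L$, defined over $\QQ$, with no common zero. Put $\xi_i=s_i/s_0$. After changing $\delta$, we may assume that $h_X(x)$ is the quantity $h$ of Section~\ref{sec:zero}. Fix an integer $\kappa>3/\delta$, and put
$$c_1=m\kappa(1+\kappa)^{m-1}\frac{L^{m-1}\cdot S}{L^m},\qquad M=\lceil6c_1e\rceil.$$
The number $c_1$ does not depend on $G$. We will prove the theorem with $3M$ in place of $ce$. From now on, implied constants may depend on $G$.

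Let $F'$ be the splitting field of $G$, let $\Gamma=\Gal(F'/F)$, and let $\pi:X'\to X$ be the normalization of $X$ in $F'$. We write $L$ also for $\pi^*L$, and we choose $\theta$ as in Section~\ref{sec:zero}.

The irreducible components of $\pi^{-1}(S)$ are pairwise disjoint. To see this, take a small polydisc in $X(\CC)$ in which $\Sigma$ is a union of coordinate hyperplanes, one of which is $S$. Each connected component of its preimage is a quotient of a polydisc obtained by extracting roots of the coordinates. Within that component, the preimage of $S$ is the image of one hyperplane, and so is irreducible. Thus
$$\pi^*S=\sum_{i\in I}S_i,$$
where the $S_i$ are effective Cartier divisors whose supports are disjoint and irreducible over $\QQ$. The group $\Gamma$ permutes them. The stabilizer of $S_i$ is a decomposition group, so its orbits on the roots of $G$ have at most $e$ elements.

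Dividing by $s_0^d$, we regard the $\QQ$-vector spaces
$$H_d=H^0(X',dL),\qquad H_{d,i}=H^0(X',dL-\kappa dS_i)$$
as subspaces of $F'$.

\begin{claim}\label{cl:count}
As $d\to\infty$ we have $\sum_{i}\dim(H_d/H_{d,i})\leq(c_1+o(1))\dim H_d$.
\end{claim}

\begin{proof}
For $0\leq n<\kappa d$, the quotient of $H^0(X',dL-nS_i)$ by $H^0(X',dL-(n+1)S_i)$ embeds in $H^0(S_i,dL-nS_i)$. By disjointness, this space is $H^0(S_i,dL-n\pi^*S)$. Choose a section of $n(L+S)+(\kappa d-n)L$ on $X$ which does not vanish identically on $S$. Since $X'$ is normal, $S_i$ has no embedded points, and multiplication by this section embeds our space in $H^0(S_i,(1+\kappa)dL)$. The sum in the claim is therefore at most
$$\kappa d\cdot\dim H^0(\pi^*S,(1+\kappa)dL)\sim\kappa d\,|\Gamma|\,(L^{m-1}\cdot S)\frac{((1+\kappa)d)^{m-1}}{(m-1)!},$$
while $\dim H_d\sim|\Gamma|(L^m)d^m/m!$. Here the intersection numbers are taken on $X$.
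\end{proof}

Note that $[F':\QQ(\xi)]=|\Gamma|(L^m)$. There are a constant $a$ and a non-zero $\Delta\in\ZZ[\xi]$ such that, for all $n$, the space $H_n$ contains the elements of $\QQ[\xi,\theta]$ of degree at most $n-a$, and $\Delta H_n$ consists of elements of $\QQ[\xi,\theta]$ of degree at most $n+a$. The second assertion follows from Cramer's rule, since for $v\in H_n$ the traces of the $v\theta^i$ to $\QQ(\xi)$, for $0\leq i<n_0$, are polynomials of degree at most $n+O(1)$.

Choose $b\geq1$ such that each $bL+\kappa S_i$ is generated by global sections. Let $\Gcal_i\subset F'$ be a finite set of non-zero generating sections, again viewed as functions. Then $\phi^dH_{d,i}\subseteq H_{(1+b)d}$ for $\phi\in\Gcal_i$. If $\lambda_{S_i}$ is an archimedean local height for $S_i$, then on $X'(\CC)$ we have
\begin{equation}\label{eq:phi}
\max_{\phi\in\Gcal_i}\log|\phi|=\kappa\lambda_{S_i}+b\log\max\{1,|\xi_1|,\dots,|\xi_m|\}+O(1).
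\end{equation}

To keep the auxiliary polynomial independent of $x$, we treat the values of $T$ at which it must vanish as variables $Y=(Y_{i,l})$, with $i\in I$ and $1\leq l\leq e$.

\begin{claim}\label{cl:aux}
For every large $d$ there is a non-zero polynomial $\Phi(T,Y)$, of degree at most $M$ in each variable, such that
\begin{equation}\label{eq:aux}
\Phi(Y_{i,l},Y)=\Delta^{-1}\phi^{-d}\,\Psi_{i,l,\phi}(Y)\qquad(i\in I,\ 1\leq l\leq e,\ \phi\in\Gcal_i)
\end{equation}
for certain polynomials $\Psi_{i,l,\phi}$. The coefficients of all these polynomials lie in $\ZZ[\xi,\theta]$ and have size $O(d)$. Those of $\Phi$ have degree at most $d$, and those of $\Psi_{i,l,\phi}$ have degree at most $(1+b)d+a$.
\end{claim}

\begin{proof}
The polynomials $\Phi$ with coefficients in $\QQ[\xi,\theta]$ of degree at most $d-a$ form a space of dimension
$$(1+o(1))(M+1)^{e|I|+1}\dim H_d.$$
For each $(i,l)$, we require that the coefficients of $\Phi(Y_{i,l},Y)$ lie in $H_{d,i}$. There are at most $2(M+1)^{e|I|}$ such coefficients. By Claim~\ref{cl:count}, the total number of linear conditions is at most
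$$2e(c_1+o(1))(M+1)^{e|I|}\dim H_d.$$
By the choice of $M$, the solutions form a space of dimension $\gg d^m$. For each solution, \eqref{eq:aux} defines polynomials $\Psi_{i,l,\phi}$ with coefficients in $\QQ[\xi,\theta]$ of the stated degree.

Now write each $\phi$ as $\phi_1/\phi_2$, with $\phi_1,\phi_2\in\ZZ[\xi,\theta]$. Regard the equations $\Delta\phi_1^d\Phi(Y_{i,l},Y)=\phi_2^d\Psi_{i,l,\phi}(Y)$ as a linear system in the rational coordinates of $\Phi$ and of all the $\Psi_{i,l,\phi}$. It has $O(d^m)$ unknowns, integer coefficients of absolute value $\exp(O(d))$, and a solution space of dimension $\gg d^m$. Siegel's lemma \cite[\S2.9]{bg} gives a non-zero integer solution with entries of absolute value $\exp(O(d))$. In it $\Phi\neq0$, because $\Phi$ determines the $\Psi_{i,l,\phi}$.
\end{proof}

Now let $x$, $\alpha$ and $\beta$ be as in the theorem. We take $U$ disjoint from $\Sigma$, and so small that every point above $U$ is general for each of the finitely many uses of that word below. Removing finitely many more points from $U$, we may assume that $h=h_X(x)$ is large. Fix a point $y\in X'(\CC)$ above $x$. Then $k=\QQ(y)$ is Galois over $\QQ$, and $\alpha=f(y)$ for some root $f\in F'$ of $G$.

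For any $y'$ above $x$ we have $\sum_i\lambda_{S_i}(y')=\lambda_S(x)+O(1)$. Since the $S_i$ are disjoint, all but one of the summands are bounded. So there is a unique index $i=i(y')$ with
\begin{equation}\label{eq:near}
\lambda_{S_i}(y')\geq\delta h-O(1).
\end{equation}
By uniqueness, $i(gy')=g\cdot i(y')$ for $g\in\Gamma$.

\begin{claim}\label{cl:orbit}
For each $i\in I$, the set $\{\sigma^{-1}\alpha:\sigma\in\Gal(k/\QQ),\ i(\sigma y)=i\}$ has at most $e$ elements.
\end{claim}

\begin{proof}
As $x$ is rational, $\sigma y=gy$ for some $g\in\Gamma$. The actions of $\sigma$ and $g$ commute, so $\sigma^{-1}y=g^{-1}y$. If $i(\sigma y)=i$, then $g$ lies in a fixed coset $g_i\Gamma_0$, where $\Gamma_0$ is the stabilizer of $i(y)$. Hence
$$\sigma^{-1}\alpha=f(g^{-1}y)=(f\circ g_0)(g_i^{-1}y)$$
for some $g_0\in\Gamma_0$. There are at most $e$ distinct functions $f\circ g_0$.
\end{proof}

For each $i$, choose roots $\alpha_{i,1},\dots,\alpha_{i,e}$ of $G_x$, repetitions allowed, which include all elements of this set. They lie in $k$ and have height $O(h)$. Write $\boldsymbol\alpha=(\alpha_{i,l})$.

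\begin{proof}[Proof of Theorem~\ref{th:measure}]
Put $\lambda=-\log|\alpha-\beta|$; we may assume that $\lambda>0$. If $h(\beta)=O(h)$, then $\lambda=O(h)$ by Liouville's inequality. So we may assume that $h(\beta)/h$ is large. Let
$$d=\lceil Mh(\beta)/h\rceil,$$
and take $\Phi$ from Claim~\ref{cl:aux}.

Expand $\iota\Phi(T,\boldsymbol\alpha+Y)$ in powers of $Y$. Choose a monomial in $Y$ of least total degree whose coefficient $\Phi_0(T)\in k[[z]][T]$ is non-zero. By minimality, $\Phi_0(\alpha_{i,l})$ is the coefficient of the same monomial in
\begin{equation}\label{eq:special}
\iota\Phi(\alpha_{i,l}+Y_{i,l},\boldsymbol\alpha+Y)=\iota(\Delta^{-1}\phi^{-d})\cdot\iota\Psi_{i,l,\phi}(\boldsymbol\alpha+Y).
\end{equation}
The polynomial $\Phi_0$ has the form required in Lemma~\ref{lem:nonzero}, the $u_n$ being the boundedly many coefficients of $\Phi$. Let $\eta>0$ be a small constant. Since $h$ and $h(\beta)/h$ are both large, so is $h(\beta)/(d+h)$, and the lemma applies. It gives a multi-index $\nu$ with $|\nu|\leq\eta d+O(1)$ such that the coefficient $q(T)\in k[T]$ of $z^\nu$ in $\Phi_0(T)$ satisfies $q(\beta)\neq0$.

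We estimate $q(\beta)$ at every place. Put $\|\xi\|_w=\max\{1,|\xi_1(x)|_w,\dots,|\xi_m(x)|_w\}$. Let $(B_w)$ denote a family of real numbers $\geq1$, which may change from line to line, with
$$\sum_wn_w\log B_w\ll\eta dh+d+h.$$
The implied constant here does not depend on $\eta$. Apply Lemma~\ref{lem:eis} to the functions $\xi_1,\dots,\xi_m$, $\theta$, $1/\Delta$ and all the $1/\phi$. It shows that the coefficients of $q$ have absolute value at most $B_w\|\xi\|_w^d$. Hence
\begin{equation}\label{eq:all}
|q(\beta)|_w\leq B_w\|\xi\|_w^d\max\{1,|\beta|_w\}^M.
\end{equation}
Applied to \eqref{eq:special}, the same lemma gives
\begin{equation}\label{eq:atalpha}
|q(\alpha_{i,l})|_w\leq B_w|\phi(y)|_w^{-d}\,\|\xi\|_w^{(1+b)d}\qquad(\phi\in\Gcal_i).
\end{equation}

Suppose that $w$ is archimedean, so that $|\cdot|_w=|\sigma(\cdot)|$ for some $\sigma\in\Gal(k/\QQ)$. Let $i=i(\sigma y)$, and choose $l$ with $\alpha_{i,l}=\sigma^{-1}\alpha$. By \eqref{eq:phi} and \eqref{eq:near}, some $\phi\in\Gcal_i$ satisfies
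$$|\phi(y)|_w=|\phi(\sigma y)|\gg\exp(\kappa\delta h)\|\xi\|_w^b.$$
Thus \eqref{eq:atalpha} gives $|q(\alpha_{i,l})|_w\leq B_w\|\xi\|_w^d\exp(-\kappa\delta dh)$. Since $\beta$ is rational, we also have $|\beta-\alpha_{i,l}|_w=|\beta-\alpha|=\exp(-\lambda)$. Expanding $q$ about $\alpha_{i,l}$, we obtain
\begin{equation}\label{eq:arch}
|q(\beta)|_w\leq B_w\|\xi\|_w^d\exp(-\min\{\kappa\delta dh,\lambda\}).
\end{equation}

Apply the product formula to $q(\beta)$, using \eqref{eq:arch} at the archimedean places and \eqref{eq:all} elsewhere. The result is
$$\min\{\kappa\delta dh,\lambda\}\leq dh+Mh(\beta)+O(\eta dh+d+h).$$
If $\eta$ is chosen small enough, and then $d$ and $h$ are large enough, the right side is at most $3dh$. As $\kappa\delta>3$, we conclude that $\lambda\leq3dh\leq3Mh(\beta)+3h$.
\end{proof}

\section{Division points near the cusp}\label{sec:cusp}

We now return to elliptic curves. Let $\phi_\ell$ and $\psi_\ell$ be the usual division polynomials, so that $x_{\ell P}=\phi_\ell(x_P)/\psi_\ell^2(x_P)$. For a point $R\neq\Ocal$ put
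$$G_{\ell,R}(T)=\phi_\ell(T)-x_R\psi_\ell^2(T)=\prod_{\ell\Theta=R}(T-x_\Theta).$$
This polynomial is monic of degree $\ell^2$, and its roots have multiplicity at most two.

\begin{lemma}\label{lem:tate}
Let $\Ecal$ be an elliptic curve over a complete discretely valued field of characteristic zero, with non-integral $j$-invariant, and let $R\neq\Ocal$ be a rational point of $\Ecal$. Then the irreducible factors of $G_{\ell,R}$ have degree at most $2\ell$.
\end{lemma}

\begin{proof}
Over an extension $F_2$ of degree at most two, $\Ecal$ is a Tate curve $\mathbb G_m/q^\ZZ$; see \cite{tate}. The point $R$ is represented by some $u\in F_2^\times$. A point $\Theta$ with $\ell\Theta=R$ is represented by a solution of $v^\ell=uq^n$ for some $n\in\ZZ$, and so is defined over $F_2(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:siegel}]
Consider the group of all rational points with a positive multiple in $\langle P_1,\dots,P_r\rangle$. Its torsion subgroup has at most two generators. Modulo torsion it is a lattice in which the $P_i$ span a sublattice of finite index, so it has a basis of points of height $O_r(Kh(E))$. After increasing $r$ and $K$, we may therefore assume that $Q\in\langle P_1,\dots,P_r\rangle$.

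Suppose that the theorem fails. Then there is a sequence of tuples $(E,P_1,\dots,P_r,Q)$, satisfying the hypotheses, along which
\begin{equation}\label{eq:counter}
\frac{\log^+|x_Q|-\epsilon\h(Q)}{h(E)}\to\infty.
\end{equation}
By \eqref{eq:hdiff}, also $\h(Q)/h(E)\to\infty$. We pass to subsequences freely, and we may assume that no $P_i$ is $\Ocal$. On a fixed curve \eqref{eq:counter} contradicts Siegel's theorem \cite[IX.3.1]{aec}, so $h(E)\to\infty$.

We first choose the variety to which Theorem~\ref{th:measure} will be applied. Each tuple gives a rational point
$$(A,B,x_{P_1},y_{P_1},\dots,x_{P_r},y_{P_r})\in\mathbb A^{2r+2}.$$
Let $Z$ be minimal among the closed subsets over $\QQ$ which contain infinitely many terms of this sequence, and discard the terms outside $Z$. Every proper closed subset of $Z$ now contains only finitely many terms. Hence $Z$ is irreducible and has dense rational points, so it is geometrically irreducible. Its dimension is positive because $h(E)\to\infty$.

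By resolution of singularities, there are a smooth projective $X$ and a simple normal crossings divisor $\Sigma$ such that $X\setminus\Sigma$ is a dense open subset of $Z$ on which $4A^3+27B^2\neq0$. Over $X\setminus\Sigma$ we have an elliptic scheme $\Ecal$ with sections $\mathcal P_1,\dots,\mathcal P_r$. All but finitely many of our tuples give points $x\in(X\setminus\Sigma)(\QQ)$, and
$$h_X(x)\ll h(E)\ll\log|j(x)|$$
by \eqref{eq:hdiff} and the hypotheses. Up to a constant, $\log|j(x)|$ is at most the local height of $x$ with respect to the polar divisor of $j$, which is supported on $\Sigma$. So there are a component $S$ of this divisor and a $\delta>0$ such that $\lambda_S(x)\geq\delta h_X(x)$ along a subsequence.

Let $c$ be the constant of Theorem~\ref{th:measure} for these data, and only now fix an integer $\ell>\max\{1,32c/\epsilon\}$. Some $P_i$ has infinite order, so we may write
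$$Q=\ell P'+R,\qquad R=\sum_ia_iP_i\neq\Ocal,\qquad0\leq a_i<2\ell,$$
with $P'\in E(\QQ)$. Along a subsequence the $a_i$ are constant. Let $\mathcal R=\sum a_i\mathcal P_i$ and $G=G_{\ell,\mathcal R}$, so that $G_x=G_{\ell,R}$. Multiplication by $\ell$ on $\Ecal$ is finite and \'etale, so the splitting field of $G$ is unramified over $X\setminus\Sigma$. By Lemma~\ref{lem:tate}, Theorem~\ref{th:measure} applies with $e=2\ell$. Its open set $U$ contains all but finitely many of our points $x$.

In what follows, implied constants may depend on $\ell$, and we discard finitely many terms where necessary. Put $\beta=x_{P'}$. Since $\ell^2\h(P')=\h(Q-R)$ and $\h(R)=O(h(E))$, we have $h(\beta)/h(E)\to\infty$ and
\begin{equation}\label{eq:hbeta}
h(\beta)\leq4\ell^{-2}\h(Q)+O(h(E)).
\end{equation}
The addition law gives
$$x_{\ell P'}-x_R=\frac{(3x_R^2+A)(x_Q-x_R)+2y_R(y_Q+y_R)}{(x_Q-x_R)^2}.$$
By \eqref{eq:counter}, the absolute value of this is at most $|x_Q|^{-1/2}\exp(O(h(E)))$, which is less than $1$. As $\beta$ is a root of the monic polynomial $\phi_\ell-x_{\ell P'}\psi_\ell^2$, we have $\log^+|\beta|=O(h(E))$. Therefore
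$$|G_x(\beta)|=|\psi_\ell^2(\beta)|\,|x_{\ell P'}-x_R|\leq|x_Q|^{-1/2}\exp(O(h(E))).$$
The roots of $G_x$ have bounded degree and height $O(h(E))$. So none of them is $\beta$, and distinct roots are at least $\exp(-O(h(E)))$ apart. Since the multiplicities are at most two, the root $\alpha$ nearest to $\beta$ satisfies
$$-\log|\alpha-\beta|\geq\tfrac14\log|x_Q|-O(h(E)).$$
Theorem~\ref{th:measure} and \eqref{eq:hbeta} now give
$$\log|x_Q|\leq8c\ell\,h(\beta)+O(h(E))\leq\frac{32c}{\ell}\h(Q)+O(h(E)),$$
which contradicts \eqref{eq:counter}.
\end{proof}

Theorem~\ref{th:main} makes no assumption on $\h(P)$. To deduce it, we first bound the height of $P$ in terms of $n$, as Ingram does in \cite{ingram}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $nP$ is integral, then $D_P=1$ and $D_{nP}$ has no primitive divisor. So it is enough to prove the second assertion. Let implied constants depend on $K$, and suppose that $D_{nP}$ has no primitive divisor, with $n\geq2$. By \eqref{eq:hdiff}, \eqref{eq:dist} and the hypothesis on $D_P$,
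\begin{equation}\label{eq:hP}
\h(P)=-\log\|P\|+O(h(E)).
\end{equation}

Suppose first that $n\|P\|<|\omega|/2$. Then $\|nP\|=n\|P\|$, so $\log^+|x_{nP}|\leq2\h(P)+O(h(E))$. Lemma~\ref{lem:prim} gives $(n^2-2)\h(P)\ll h(E)\log n$, and $n$ is bounded by Lemma~\ref{lem:lang}.

Otherwise, \eqref{eq:hP} gives $\h(P)\leq\log n+O(h(E))$. Lemmas~\ref{lem:lang}, \ref{lem:prim} and~\ref{lem:david} then yield $n^2\ll(h(E)+\log n)^{O(1)}$. It follows that $\log n\ll h(E)$, and hence that $\h(P)\ll h(E)$. We may now apply Theorem~\ref{th:siegel} with $r=1$ and $\epsilon=1/2$, to obtain
$$\log^+|x_{nP}|\leq\tfrac12n^2\h(P)+O(h(E)).$$
By Lemma~\ref{lem:prim} we have $n^2\h(P)\ll h(E)\log n$, and Lemma~\ref{lem:lang} again bounds $n$.
\end{proof}

\begin{remark}
The hypothesis on $\rho(E)$ is what places $x$ near a pole of $j$. Along a divisor on which $j$ is finite, $G$ may remain irreducible, and Theorem~\ref{th:measure} then says no more than Liouville's inequality. This is why the method does not reach all curves.
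\end{remark}

\section{One-parameter families}\label{sec:pencil}

Let $\Ecal$ be as in Theorem~\ref{th:pencil}, and let $E_t$ be its fibre at an integer $t$. Implied constants may now depend on $\Ecal$, and $|t|$ is always assumed large. The group $\Ecal(\QQ(t))$ is finitely generated, and the canonical height is positive definite on $\Ecal(\QQ(t))\otimes\RR$. Let $P_1,\dots,P_r$ consist of a basis modulo torsion, together with generators of the torsion subgroup. Write each section as $Q=\sum n_iP_i$, with bounded coefficients at the torsion generators, and put $N=N(Q)=\max\{1,|n_1|,\dots,|n_r|\}$.

We have $h(E_t)\ll\log|t|$ and $\h(P_{i,t})\ll\log|t|$. By Silverman's specialization theorem \cite{silvspec}, the matrix of height pairings of the $P_{i,t}$, divided by $\log|t|$, converges to that of the $P_i$. Hence
\begin{equation}\label{eq:spec}
\h(Q_t)\gg N^2\log|t|
\end{equation}
for all $Q$ of infinite order.

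\begin{proposition}\label{prop:pencil}
Let $\epsilon>0$. For all integers $t$ with $|t|$ large in terms of $\epsilon$, and all sections $Q$ with $Q_t\neq\Ocal$,
$$\log^+|x_{Q_t}|\leq\epsilon\,\h(Q_t)+O_\epsilon(\log|t|).$$
\end{proposition}

\begin{proof}
If $j(\Ecal)$ has a pole at infinity, then $h(E_t)\asymp\log|t|\asymp\log|j(E_t)|$, and the proposition is a case of Theorem~\ref{th:siegel}.

Suppose that $j(\Ecal)$ is finite at infinity. We may assume that $Q$ has infinite order and that $\log^+|x_{Q_t}|>\epsilon\h(Q_t)$. By \eqref{eq:dist}, \eqref{eq:spec} and Lemma~\ref{lem:david}, we have $N^2\ll_\epsilon(\log|t|+\log N)^{O(1)}$, and so
\begin{equation}\label{eq:Nsmall}
N\leq(\log|t|)^{O(1)}.
\end{equation}
We will show that $\log^+|x_{Q_t}|\ll\log|t|$.

Substitute $t=s^{-12}$, and let $v=\max\{3\deg A,2\deg B\}$. The polynomials $A^*=s^{4v}A(s^{-12})$ and $B^*=s^{6v}B(s^{-12})$ lie in $\ZZ[s]$ and do not both vanish at $s=0$. As $j$ is finite there, the model $\Ecal^*:y^2=x^3+A^*x+B^*$ has a smooth fibre $E^*$ at $s=0$. The sections specialize to rational points of $E^*$.

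On a small disc about $s=0$, choose a holomorphic basis $\omega_1(s),\omega_2(s)$ of the periods of $\Ecal^*$, and holomorphic elliptic logarithms $z_i(s)$ of the $P_i$. Let $s_t$ be a value of $t^{-1/12}$. The smallest elliptic logarithm of $Q$ on the fibre at $s_t$ is $\Lambda(s_t)$, where
$$\Lambda=\sum_in_iz_i+m_1\omega_1+m_2\omega_2,\qquad m_1,m_2\in\ZZ,\quad m_1,m_2=O(N).$$
The function $\Lambda$ is not identically zero, because $Q_t\neq\Ocal$. The two models differ by a fixed power of $s$, so it suffices to show that $|\Lambda(s_t)|\geq|t|^{-O(1)}$.

If $\Lambda(0)\neq0$, then $\Lambda(0)$ is either a non-zero period of $E^*$ or a logarithm of a non-zero point of $E^*$. Lemma~\ref{lem:david} for the fixed curve $E^*$, together with \eqref{eq:Nsmall}, gives $|\Lambda(0)|\geq|t|^{-1/24}$. Since $\Lambda(s_t)-\Lambda(0)=O(N|t|^{-1/12})$, the required bound follows.

Suppose that $\Lambda(0)=0$. The integer combinations of $z_1,\dots,z_r,\omega_1,\omega_2$ which vanish at $0$ form a finitely generated group. Each is the formal logarithm of a section passing through the origin of $E^*$, and so is a power series in $s$ with rational coefficients. By finite generation, the non-zero series in this group have bounded order, and their leading coefficients have bounded denominators. Thus
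$$\Lambda(s_t)=s_t^{\,n}\big(a+O(N|s_t|)\big),\qquad n=O(1),\quad|a|\gg1,$$
and \eqref{eq:Nsmall} again gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pencil}]
Take $\epsilon=1/2$ in Proposition~\ref{prop:pencil}. If $P_t$ is integral, then the proposition and \eqref{eq:hdiff} give $\h(P_t)\ll\log|t|$. By \eqref{eq:spec}, $P$ belongs to a finite set independent of $t$. An element of $\QQ(t)$ which is not a polynomial takes integer values at only finitely many integers. So once $|t|$ is large, $x_P$ is a polynomial, and then so is $y_P$. This proves (a).

For (b), suppose that $n\geq2$ and that $D_{nP_t}$ has no primitive divisor. Lemma~\ref{lem:prim} and the proposition give $n^2\h(P_t)\ll\log|t|\log n$. By \eqref{eq:spec}, this bounds $n$ independently of $P$ and $t$.
\end{proof}

When $j$ has a pole at infinity, Theorem~\ref{th:siegel} also covers the rational points which have a specialized section as a multiple. Since specialization preserves the rank of $\Ecal(\QQ(t))$ by \eqref{eq:spec}, we obtain the Hall--Lang bound on all fibres where the rank does not jump.

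\begin{corollary}
Suppose that $j(\Ecal)$ has a pole at infinity. There is a constant $C$ such that, if $|t|>C$ and $E_t(\QQ)$ has the same rank as $\Ecal(\QQ(t))$, then every integral point $(x,y)$ on $E_t$ satisfies $|x|\leq|t|^C$.
\end{corollary}

\end{document}
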